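\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\e}{\epsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cl}[1]{\langle #1 \rangle}
\newcommand{\blk}[4]{\begin{pmatrix} #1 & #2 \\ #3 & #4 \end{pmatrix}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Positive matrices and Williams' conjecture]{Positive matrices over dense rings and Williams' shift equivalence conjecture}
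\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $\cU$ be a dense subring of $\R$.
We show that primitive matrices of positive trace which are strong shift equivalent over $\cU$ are strong shift equivalent over its nonnegative part.
This proves the positive rational shift equivalence conjecture: Williams' conjecture, which is false over $\Z$, holds for positive matrices over $\Q$, and over every other subfield of $\R$.
Consequently, shift equivalent mixing shifts of finite type with a fixed point become conjugate after multiplication by a full shift.
A $3 \times 3$ example shows that over $\R$ the hypothesis on the trace cannot be removed.
\end{abstract}

\section{Introduction}
Our main result is the theorem below.

\begin{thm}
\label{Main}
Let $\cU$ be a dense unital subring of $\R$, and let $A$ and $B$ be primitive matrices over $\cU$ with positive trace.
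If $A$ and $B$ are strong shift equivalent over $\cU$, then they are strong shift equivalent over $\cU_+$.
\end{thm}

Here $\cU_+ := \cU \cap [0,\infty)$, and the other terms are recalled in Section \ref{Prelim}.
Every unital subring of $\R$ other than $\Z$ is dense, and every matrix with positive entries is primitive with positive trace.
When $\cU$ is a field, the hypothesis says only that $A$ and $B$ are shift equivalent.

Williams \cite{Williams} proved that two nonnegative integer matrices define conjugate shifts of finite type exactly when they are strong shift equivalent over $\Z_+$.
His conjecture that the weaker relation of shift equivalence suffices was refuted, for primitive matrices, by Kim and Roush \cite{KR99}.
The corresponding statement for positive matrices over $\Q$ appears in Boyle's problem list \cite{Boyle} as the \emph{positive rational shift equivalence conjecture}.
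Theorem \ref{Main} proves it (Corollary \ref{Fields}).
The theorem also has a consequence over the integers: if two mixing shifts of finite type with a fixed point are shift equivalent, then their products with the full shift on $2^j$ symbols are conjugate for all large $j$ (Corollary \ref{Stable}).

The best earlier results known to us come from the path methods of Kim and Roush \cite{KR91,KR92}, as extended by Boyle, Kim and Roush \cite{BKR}.
In \cite{BKR}, Theorem \ref{Main} is proved for positive matrices with only one nonzero eigenvalue.
It is also shown there that the positive matrices in a similarity class over $\cU$ fall into finitely many strong shift equivalence classes over $\cU_+$, and that positive real matrices joined by a path of shift equivalent positive matrices are strong shift equivalent over $\R_+$.
What was missing was a general way to produce such a path, and that is what we supply.

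The construction rests on an idea of Tikuisis \cite{Tikuisis}, who showed that another conjecture which fails over $\Z$, the unimodularity conjecture of Effros and Shen, holds over subfields of $\R$.
He exhausts a positive cone by nested simplicial cones of one fixed dimension, built from matrices of the form $I + \e J$ with $J$ the all-ones matrix.
We use such a family of cones to pass from one positive form of a matrix to another, and then assemble the cones into a single larger matrix which can be deformed.

Some condition on the trace is needed.
Theorem \ref{TraceZero} gives two similar primitive real $3 \times 3$ matrices of trace zero which are not strong shift equivalent over $\R_+$.
We do not settle the case of trace zero over $\Q$, nor the case of positive matrices over $\Z$.

\section{Preliminaries}
\label{Prelim}
We collect the definitions and the few standard facts that are needed; a general reference is the book of Lind and Marcus \cite{LM}.
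Throughout, $\cU$ is a dense unital subring of $\R$.
Inequalities between matrices are entrywise, and a matrix $X$ is \textbf{positive}, written $X > 0$, if all its entries are positive.
A nonnegative square matrix is \textbf{primitive} if it has a positive power.
We write $\one$ for a column of ones, $J$ for a matrix of ones, and $e_i$ for the standard basis vectors, with sizes determined by the context.

\begin{defn}
Let $\mathcal{S}$ be a unital subring of $\R$, or the nonnegative part of one, and let $A,B$ be square matrices over $\mathcal{S}$, possibly of different sizes.

They are \textbf{elementary equivalent} over $\mathcal{S}$ if $A = RS$ and $B = SR$ for some matrices $R,S$ over $\mathcal{S}$.
They are \textbf{strong shift equivalent} over $\mathcal{S}$ if they are joined by a finite chain of elementary equivalences over $\mathcal{S}$.

They are \textbf{shift equivalent} over $\mathcal{S}$ if there are matrices $R,S$ over $\mathcal{S}$ and an integer $\ell \geq 1$ with
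\[ AR = RB, \quad SA = BS, \quad RS = A^\ell, \quad SR = B^\ell. \]
\end{defn}

We write $A \sim B$ for strong shift equivalence over $\cU_+$, and a \textbf{class} will mean an equivalence class for $\sim$.

Strong shift equivalence implies shift equivalence, and similar matrices over a ring are elementary equivalent over that ring.
Over a field, a nonzero singular matrix factors through a space of smaller dimension.
Hence every non-nilpotent matrix is strong shift equivalent to an invertible one, namely its restriction to its eventual range, which we call its \textbf{invertible part}.
Shift equivalent invertible matrices are similar.
So for non-nilpotent matrices over a field, shift equivalence, strong shift equivalence and similarity of the invertible parts all coincide.

Shift equivalence also implies strong shift equivalence over any Dedekind domain \cite{BH}; we use this only in Corollary \ref{Stable}.
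Over general rings the two relations differ \cite{BS}, which is why Theorem \ref{Main} is stated in terms of the stronger one.

\begin{defn}
A \textbf{frame} is a matrix $G \in \GL_n(\R)$.
It is a \textbf{positive frame for} a real $n \times n$ matrix $M$ if $G^{-1}MG > 0$.
It is a \textbf{$\cU$-frame} if it is a positive real multiple of an element of $\GL_n(\cU)$.
\end{defn}

One should think of a frame $G$ as the simplicial cone $G\R_+^n$ with a choice of generators.
The inequality $G^{-1}G' \geq 0$ says that the cone of $G'$ lies inside the cone of $G$.
Since $\mathrm{SL}_n(\R)$ is generated by elementary matrices and $\cU$ is dense, the $\cU$-frames are dense in $\GL_n(\R)$.
If $M$ is over $\cU$ and $G$ is a $\cU$-frame, then $G^{-1}MG$ is over $\cU$.

\section{Outline of the proof}
Lemmas \ref{Similar} and \ref{Positive} reduce Theorem \ref{Main} to the case where $A$ and $B$ are positive and similar over $\cU$.
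Then $A$ and $B$ are the matrices of one linear map in two positive frames.

A matrix $M$ over $\cU$ and a positive real frame $G$ for it determine a class $\cl{M,G}$, which does not change when $G$ is moved continuously (Lemma \ref{Local}).
If $M$ is a triangular extension of $A$ by a nilpotent block, the extension may be moved as well (Lemma \ref{Deform}).
These lemmas, like the two reductions, are forms of results in \cite{KR91,KR92,BKR}.
We prove them in the form that we need, so that the proof of Theorem \ref{Main} is self-contained.

The new step is Proposition \ref{Key}.
We expand the cone belonging to $B$ through a nested family of simplicial cones which exhausts an open half-space (Lemma \ref{Cones}).
This gives frames $G_0,\dots,G_K$, the first presenting $B$ and the last presenting $A$ up to diagonal conjugation, such that
\[ G_i^{-1}AG_0 \geq 0 \quad \text{and} \quad G_i^{-1}AG_{\min(i+1,K)} \geq 0 \qquad (0 \leq i \leq K). \]
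These are exactly the transitions of the classical success-run Markov chain, which moves from $i$ to $\min(i+1,K)$ with probability $s$ and returns to $0$ with probability $1-s$.
Its transition matrix $H_s$ has $1$ as its only nonzero eigenvalue, and that eigenvalue is simple.
Therefore $H_s \otimes A$ is a nilpotent extension of $A$, and it is nonnegative in the frame $\diag(G_0,\dots,G_K)$.

At $s=0$ the chain is absorbed at the state which presents $B$, and at $s=1$ it is absorbed at the state which presents $A$.
A correction of rank one makes all the matrices along the way positive (Lemma \ref{Config}), and so the class is the same at both ends.

\section{The proof in detail}
The first lemma describes the nested cones.
Let $A$ be a positive $n \times n$ matrix with spectral radius $\lambda$.
By Perron's theorem there are positive columns $r,l$, each unique up to a scalar, with $Ar = \lambda r$ and $l^TA = \lambda l^T$.
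We normalize them so that $l^Tr = 1$, and put
\[ \Pi := rl^T, \qquad T_t := \Pi + t(I - \Pi) \quad (t > 0). \]
Call a frame $G$ \textbf{centred} if $G\one = r$ and $l^TG > 0$.
For centred frames $G$ and $G'$ we have
\begin{equation}
\label{PiPositive}
G^{-1}\Pi G' = \one\, l^TG' > 0.
\end{equation}

\begin{lemma}
\label{Cones}
Let $G,G'$ be centred frames, and let $C$ be a matrix with $\Pi C = C\Pi = c\Pi$ for some $c > 0$.
Then:
\begin{enumerate}
\item $T_sT_t = T_{st}$, the matrix $T_t$ commutes with $C$, and $T_tG$ is centred;
\item $(T_tG)^{-1}CG' > 0$ for all sufficiently large $t$; and
\item if $G^{-1}CG' \geq 0$, then $(T_tG)^{-1}CG' \geq 0$ for all $t \geq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $\Pi^2 = \Pi$, $T_tr = r$ and $l^TT_t = l^T$.
In particular $T_t^{-1} = t^{-1}I + (1-t^{-1})\Pi$, so that
\[ (T_tG)^{-1}CG' = t^{-1}\,G^{-1}CG' + (1-t^{-1})\,c\,G^{-1}\Pi G'. \]
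Parts (ii) and (iii) now follow from \eqref{PiPositive}.
\end{proof}

The matrix $G^{-1}T_t^{-1}G = t^{-1}I + (1-t^{-1})\one\, l^TG$ is a weighted form of the blocks $I + \e J$ of \cite{Tikuisis}.
The cones $T_tG\R^n_+$ increase with $t$, and their union is $\{0\} \cup \{x : l^Tx > 0\}$.
The same blocks give a common refinement of any two nearby cones, as follows.

\begin{lemma}
\label{Local}
Let $M$ be a square matrix over $\cU$, and let $G$ be a positive frame for $M$.
Then the matrices $F^{-1}MF$, for all $\cU$-frames $F$ sufficiently close to $G$, are positive and belong to one class.
\end{lemma}

\begin{proof}
Choose $\e > 0$ such that $(I+\e J)^{-1}G^{-1}MG > 0$.
Choose a $\cU$-frame $F_0$ so close to $G(I + \e J)$ that
\[ G^{-1}F_0 > 0 \quad \text{and} \quad F_0^{-1}MG > 0. \]
These inequalities persist when $G$ is replaced by a nearby $\cU$-frame $F$.
After multiplying by positive scalars, we may assume that $F$ and $F_0$ are invertible over $\cU$.
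Then $R := F^{-1}F_0$ and $S := F_0^{-1}MF$ are positive matrices over $\cU$, with $RS = F^{-1}MF$ and $SR = F_0^{-1}MF_0$.
The last matrix does not depend on $F$.
\end{proof}

\begin{notation}
The class given by Lemma \ref{Local} is denoted by $\cl{M,G}$.
\end{notation}

Approximation by $\cU$-frames gives the following properties at once.
\begin{enumerate}
\item[(\textbf{C1})] The class $\cl{M,G}$ is constant along paths of positive frames for $M$.
If $G$ is a $\cU$-frame, it is the class of $G^{-1}MG$.
\item[(\textbf{C2})] If $X$ is invertible over $\cU$, then $\cl{M,XG} = \cl{X^{-1}MX,G}$.
\item[(\textbf{C3})] If $R,S$ are matrices over $\cU$ and $G,G'$ are frames with $G^{-1}RG' > 0$ and $(G')^{-1}SG > 0$, then $\cl{RS,G} = \cl{SR,G'}$.
\end{enumerate}

We now turn to extensions.
Write $\iota$ for the block column $\binom{I}{0}$.

\begin{lemma}
\label{Extend}
Let $G$ be a positive frame for a real matrix $M$, and let
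\[ M^+ := \blk{M}{X}{0}{0} = \iota\,(M \ \ X) \]
be square, with $X$ real.
Then there is a frame $G^+$ such that
\begin{equation}
\label{ExtendIneq}
(G^+)^{-1}\iota\, G > 0 \quad \text{and} \quad G^{-1}(M \ \ X)\,G^+ > 0.
\end{equation}
Any such $G^+$ is a positive frame for $M^+$, and $\cl{M^+,G^+} = \cl{M,G}$ if $M^+$ is over $\cU$.
\end{lemma}

\begin{proof}
Put $F := \blk{G}{GJ}{0}{\delta I}$ with $\delta > 0$.
Then $F^{-1}\iota\, G = \iota$, and
\[ G^{-1}(M \ \ X)\,F = (G^{-1}MG \ \ \ G^{-1}MGJ + \delta G^{-1}X), \]
which is positive if $\delta$ is small.
Hence $G^+ := F(I+\e J)^{-1}$ satisfies \eqref{ExtendIneq} for small $\e > 0$.
The product of the two matrices in \eqref{ExtendIneq} is $(G^+)^{-1}M^+G^+$.
The last assertion follows from (\textbf{C3}), since $(M \ \ X)\,\iota = M$.
\end{proof}

For a square matrix $A$ and $k \geq 1$, let $\cE_k(A)$ be the set of all real matrices
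\[ \blk{A}{X}{0}{N} \]
in which $N$ is a strictly upper triangular $k \times k$ matrix.
If $A$ is over $\cU$, then the matrices over $\cU$ are dense in $\cE_k(A)$.

\begin{lemma}
\label{Deform}
Let $A$ be a square matrix over $\cU$, let $M_* \in \cE_k(A)$, and let $G_*$ be a positive frame for $M_*$.
Then $\cl{M,G}$ takes a single value on all pairs $(M,G)$ sufficiently close to $(M_*,G_*)$ for which $M \in \cE_k(A)$ is over $\cU$.
\end{lemma}

\begin{proof}
For such pairs, $\cl{M,G} = \cl{M,G_*}$ by (\textbf{C1}).
So it suffices to compare $\cl{M,G_*}$ and $\cl{M',G_*}$, where $M,M' \in \cE_k(A)$ are over $\cU$ and close to $M_*$.
Let $N,N',N_*$ be the lower right $k \times k$ blocks of $M,M',M_*$.

The matrix $L_* := M_* \oplus N_*$ is obtained from $M_*$ in $k$ steps, each of which adjoins a column and a zero row.
Applying Lemma \ref{Extend} at each step, starting from $G_*$, we obtain a positive frame $\Gamma$ for $L_*$.
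The finitely many strict inequalities \eqref{ExtendIneq} survive a small perturbation of $L_*$.
Thus there is a neighbourhood $\mathcal{V}$ of $L_*$ such that, for every matrix $Y$ of the same size as $M_*$,
\begin{equation}
\label{Tower}
\cl{L,\Gamma} = \cl{Y,G_*} \quad \text{if } L \in \cE_k(Y) \cap \mathcal{V} \text{ is over } \cU.
\end{equation}

Let $P := (0 \ \ I_k)$ and $\Delta := (M'-M)P^T$.
The matrices $M$ and $M'$ differ only in their last $k$ columns, so $\Delta P = M'-M$.
Also $P\Delta = N'-N$, $PM' = N'P$ and $PM_* = N_*P$.
Put
\[ L := \blk{M}{\Delta}{0}{N'}, \qquad L' := \blk{M'}{\Delta}{0}{N}, \qquad \Phi_u := \blk{I}{0}{uP}{I}. \]
The identities just listed give
\[ L\Phi_1 = \blk{M'}{\Delta}{N'P}{N'} = \Phi_1L', \]
and they show that every $\Phi_u$ commutes with $L_*$.
In particular, $\Phi_u\Gamma$ is a positive frame for $L_*$ for all $u \in [0,1]$.

If $M$ and $M'$ are close enough to $M_*$, then $L,L' \in \mathcal{V}$ and, by compactness of $[0,1]$, all these frames are positive for $L$ as well.
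Using \eqref{Tower}, (\textbf{C1}), (\textbf{C2}) and \eqref{Tower} in turn, we get
\[ \cl{M,G_*} = \cl{L,\Gamma} = \cl{L,\Phi_1\Gamma} = \cl{L',\Gamma} = \cl{M',G_*}. \qedhere \]
\end{proof}

With $A$ fixed, we may therefore define $\cl{M_*,G_*}$ to be this single value, for every \emph{real} $M_* \in \cE_k(A)$ and every positive frame $G_*$ for it.
The result is a locally constant function of the pair $(M_*,G_*)$.

We can now describe the matrices that make up our path.
Let $A$ be a positive $n \times n$ matrix over $\cU$, with $\lambda$ and $\Pi$ as above.
Fix $\gamma \in (0,\lambda)$ and an integer $K \geq 1$, and set
\[ \hat A := A - \gamma\Pi. \]
For centred frames $G,G'$, write
\[ G \to G' \quad \text{if} \quad G^{-1}\hat AG' \geq 0. \]
Lemma \ref{Cones} applies to $C = \hat A$, as well as to $C = I$ and $C = A$.
In particular, $G \to G'$ if and only if $T_tG \to T_tG'$.

Let $Z$ be the matrix, with rows and columns indexed by $\{0,\dots,K\}$, such that $Z_{ij} = 1$ if $j = \min(i+1,K)$ and $Z_{ij} = 0$ otherwise.

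\begin{defn}
A \textbf{configuration} is a tuple $(H;G_0,\dots,G_K)$, where
\[ H = sZ + (1-s)\one e_m^T \]
for some $s \in [0,1]$ and $m \in \{0,\dots,K\}$, and where $G_0,\dots,G_K$ are centred frames such that $G_i \to G_j$ whenever $H_{ij} > 0$.
\end{defn}

In the next proof, the amount $\gamma$ by which we have lowered the Perron eigenvalue is restored by a positive perturbation of rank one.
Such perturbations go back to Brauer \cite{Brauer}.

\begin{lemma}
\label{Config}
One can assign a class to each configuration in such a way that:
\begin{enumerate}
\item the class is constant along continuous paths of configurations; and
\item if $H = \one e_m^T$ and $G_i^{-1}G_m \geq 0$ for all $i$, then the class is $\cl{A,G_m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a configuration, put $\gamma' := \gamma/(K+1)$ and
\[ L := H \otimes \hat A + \gamma' J \otimes \Pi, \qquad D := \diag(G_0,\dots,G_K), \]
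where $J$ has size $K+1$.
The $(i,j)$ block of $D^{-1}LD$ is
\[ H_{ij}\,G_i^{-1}\hat AG_j + \gamma'\,G_i^{-1}\Pi G_j. \]
The first term is nonnegative and the second is positive by \eqref{PiPositive}.
So $D^{-1}LD > 0$.

Let $Q$ be the invertible matrix with columns $\one,e_0,\dots,e_{K-1}$.
We have $Z\one = \one$, $Ze_0 = 0$ and $Ze_j = e_{j-1}$ for $1 \leq j \leq K-1$, while $\one e_m^T$ and $J$ have range $\R\one$.
Therefore
\[ Q^{-1}HQ = \blk{1}{*}{0}{sN} \quad \text{and} \quad Q^{-1}JQ = \blk{K+1}{*}{0}{0}, \]
with $N$ strictly upper triangular.
As $\hat A + \gamma\Pi = A$, it follows that
\[ M := (Q \otimes I)^{-1}L\,(Q \otimes I) = \blk{A}{*}{0}{sN \otimes \hat A} \in \cE_{Kn}(A). \]
Moreover, $\Gamma := (Q \otimes I)^{-1}D$ is a positive frame for $M$.
We assign to the configuration the class $\cl{M,\Gamma}$.

(i)
The pair $(M,\Gamma)$ depends continuously on the configuration, so this follows from Lemma \ref{Deform}.

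(ii)
In this case $L = (\one \otimes I)P$, where $P := e_m^T \otimes \hat A + \gamma'\one^T \otimes \Pi$.
Since $(Q \otimes I)\iota = \one \otimes I$, we have $M = \iota\,(A \ \ X)$ with $(A \ \ X) = P\,(Q \otimes I)$.
The matrix $\Gamma^{-1}\iota\,G_m$ is the block column with entries $G_i^{-1}G_m$.
It is thus nonnegative, and it has no zero column.
Also
\[ G_m^{-1}(A \ \ X)\,\Gamma = G_m^{-1}PD > 0, \]
by \eqref{PiPositive} and because $H_{mm} = 1$ forces $G_m \to G_m$.

Replace $\Gamma$ by $\Gamma(I+\e J)^{-1}$ for a small $\e > 0$, and replace $X$ by a nearby matrix over $\cU$.
By Lemma \ref{Deform} the class does not change.
Both $\Gamma^{-1}\iota\,G_m$ and $G_m^{-1}(A \ \ X)\,\Gamma$ are now positive, and (\textbf{C3}) gives $\cl{M,\Gamma} = \cl{A,G_m}$.
\end{proof}

\begin{prop}
\label{Key}
If $A$ and $B$ are positive matrices over $\cU$ which are similar over $\cU$, then $A \sim B$.
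\end{prop}

\begin{proof}
Let $B = W^{-1}AW$ with $W \in \GL_n(\cU)$.
The vector $W^{-1}r$ is an eigenvector of $B$ for its spectral radius $\lambda$.
Replacing $W$ by $-W$ if necessary, we may assume that $W^{-1}r > 0$.
Then $l^TW$ is a left eigenvector of $B$ for $\lambda$ with $(l^TW)(W^{-1}r) = 1$, so $l^TW > 0$.
Hence
\[ F := \diag(r) \quad \text{and} \quad G := W\diag(W^{-1}r) \]
are centred, and both are positive frames for $A$.
Moving the diagonal factors to $I$ and using (\textbf{C1}), we see that $\cl{A,F}$ is the class of $A$ and $\cl{A,G}$ is the class of $B$.
Since $T_t$ commutes with $A$, (\textbf{C1}) also gives $\cl{A,T_tF} = \cl{A,F}$ for all $t > 0$.

We make four choices, in this order.
Take $\gamma \in (0,\lambda)$ so small that $F^{-1}\hat AF > 0$ and $G^{-1}\hat AG > 0$.
Take $\tau > 1$ so close to $1$ that $G \to T_\tau G$.
By Lemma \ref{Cones} (ii), we may then take $t_0$ with $(T_{t_0}F)^{-1}G \geq 0$, and finally $K \geq 1$ with $T_{\tau^{K-1}}G \to T_{t_0}F$.
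Define
\[ G_i := T_{\tau^i}G \quad (0 \leq i < K), \qquad G_K := T_{t_0}F. \]
By these choices,
\begin{equation}
\label{Forward}
G_i \to G_{i+1} \quad (0 \leq i < K), \qquad G_K \to G_K.
\end{equation}
We also have $G_i^{-1}G_0 \geq 0$ for every $i$: for $i < K$ by Lemma \ref{Cones} (iii) with $C = I$, and for $i = K$ by the choice of $t_0$.
Multiplying by $G_0^{-1}\hat AG_0 \geq 0$ gives
\begin{equation}
\label{Back}
G_i \to G_0 \quad (0 \leq i \leq K).
\end{equation}

We now follow a path of configurations made of three pieces.

(a)
By \eqref{Forward} and \eqref{Back},
\[ (sZ + (1-s)\one e_0^T;\ G_0,\dots,G_K) \]
is a configuration for each $s \in [0,1]$.
Let $s$ increase from $0$ to $1$.

(b)
For $t \geq 1$, put $G_i(t) := T_{t^{K-i}}G_i$, so that $G_K(t) = G_K$.
For $i < K$, the relation $G_i(t) \to G_{i+1}(t)$ is equivalent to $T_tG_i \to G_{i+1}$, which holds by \eqref{Forward} and Lemma \ref{Cones} (iii).
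Hence
\[ (Z;\ G_0(t),\dots,G_K(t)) \]
is a configuration.
Let $t$ increase from $1$ to a value $t_1$ for which $G_i(t_1)^{-1}G_K \geq 0$ for all $i$.
Such a value exists by Lemma \ref{Cones} (ii).

(c)
Since $G_K \to G_K$, the choice of $t_1$ gives $G_i(t_1) \to G_K$ for all $i$.
Hence
\[ (sZ + (1-s)\one e_K^T;\ G_0(t_1),\dots,G_K(t_1)) \]
is a configuration for each $s \in [0,1]$.
Let $s$ decrease from $1$ to $0$.

By Lemma \ref{Config} (ii), the class at the start of (a) is $\cl{A,G_0}$, which is the class of $B$.
The class at the end of (c) is $\cl{A,G_K}$, which is the class of $A$.
By Lemma \ref{Config} (i) they are equal.
\end{proof}

It remains to carry out the two reductions.
Both are known (see \cite{BKR}), and the algebraic part of the first is due to Maller and Shub \cite{MS}.

\begin{lemma}
\label{Similar}
Let $A$ and $B$ be positive matrices which are strong shift equivalent over $\cU$.
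Then there are positive matrices $A' \sim A$ and $B' \sim B$ which are similar over $\cU$.
\end{lemma}

\begin{proof}
All matrices and similarities in this proof are over $\cU$.
Call $M'$ an \emph{enlargement} of $M$ if it is similar to a matrix $\blk{M}{X}{Y}{0}$ in which $X = 0$ or $Y = 0$.
This depends only on the similarity classes of $M$ and $M'$.

The matrices $RS$ and $SR$ have a common enlargement, because
\[ \blk{I}{0}{S}{I}\blk{RS}{R}{0}{0} = \blk{0}{R}{0}{SR}\blk{I}{0}{S}{I}. \]
Any two enlargements of $M$, given by $(X_1,Y_1)$ and $(X_2,Y_2)$, also have a common enlargement, namely
\[ \begin{pmatrix} M & X_1 & X_2 \\ Y_1 & 0 & 0 \\ Y_2 & 0 & 0 \end{pmatrix}. \]
Repeated use of the second fact shows that the relation of having a common iterated enlargement is transitive.
So, by the first fact, $A$ and $B$ have a common iterated enlargement $M$.

Every enlargement of a positive matrix $C$ is similar to a positive matrix in the class of $C$.
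When $Y = 0$, this follows from Lemma \ref{Extend} with $G = I$, on taking a $\cU$-frame close to $G^+$.
When $X = 0$, it follows by transposition.
By induction, $M$ is similar both to a positive matrix $A' \sim A$ and to a positive matrix $B' \sim B$.
\end{proof}

\begin{lemma}
\label{Positive}
If $A$ is an irreducible nonnegative matrix over $\cU$ with positive trace, then $A \sim A'$ for some positive matrix $A'$.
\end{lemma}

\begin{proof}
We first produce a positive row.
Suppose that $A_{vv} > 0$ and that row $v$ has $z > 0$ zero entries.
By irreducibility there are indices $j,k$ with $A_{vj} > 0$, $A_{jk} > 0$ and $A_{vk} = 0$; note that $j \neq v$.
Choose $\delta \in \cU$ with $0 < \delta < A_{vv}$, and put
\[ R := (A - \delta e_ve_v^T \ \ \ \delta e_v), \qquad S := \begin{pmatrix} I \\ e_v^T \end{pmatrix}. \]
Then $RS = A$, and $C := SR$ is irreducible.
If $w$ is the new index, then row $w$ of $C$ equals row $v$, and column $w$ is $\delta(e_v+e_w)$.

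Let $E := I + \e e_we_j^T$, with $\e \in \cU$ small and positive.
Column $j$ of $C$ is positive in rows $v$ and $w$, so $CE^{-1}$ is nonnegative with the same support as $C$.
Thus $C = (CE^{-1})E \sim ECE^{-1}$.
The last matrix is irreducible, its $(w,w)$ and $(w,k)$ entries are positive, and its row $w$ has fewer than $z$ zero entries.
After finitely many such steps we may assume that $A$ has a positive row.

If some row is still not positive, then by irreducibility there are a row $i$ which is not positive and a positive row $v$ with $A_{iv} > 0$.
This time let $E := I + \e e_v(\one - e_v)^T$, whose inverse is $I - \e e_v(\one-e_v)^T$.
For small positive $\e \in \cU$, the matrix $E^{-1}A$ is nonnegative with the same support as $A$, so $A \sim E^{-1}AE$.
Right multiplication by $E$ adds a positive multiple of column $v$ to every other column.
Hence row $i$ becomes positive and no positive entry is lost.
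Repeating this gives a positive matrix.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By Lemma \ref{Positive} we may assume that $A$ and $B$ are positive; they remain strong shift equivalent over $\cU$.
By Lemma \ref{Similar} we may assume in addition that they are similar over $\cU$.
Then $A \sim B$ by Proposition \ref{Key}.
\end{proof}

\section{Consequences}

The case $\F = \Q$ of the first corollary contains the positive rational shift equivalence conjecture.

\begin{cor}
\label{Fields}
Let $\F$ be a subfield of $\R$, and let $A$ and $B$ be primitive matrices over $\F$ with positive trace.
The following are equivalent:
\begin{enumerate}
\item $A$ and $B$ are strong shift equivalent over $\F_+$;
\item $A$ and $B$ are shift equivalent over $\F_+$;
\item the invertible parts of $A$ and $B$ are similar over $\F$.
\end{enumerate}
In particular, strong shift equivalence over $\Q_+$ is decidable for such matrices.
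\end{cor}

\begin{proof}
By Section \ref{Prelim}, (i) implies (ii), (ii) implies (iii), and (iii) implies strong shift equivalence over $\F$.
Theorem \ref{Main} then gives (i).
Condition (iii) can be tested by computing rational canonical forms.
\end{proof}

For a square matrix $A$ over $\Z_+$, let $X_A$ be the edge shift that it defines.
Thus $X_k$ is the full shift on $k$ symbols, and $X_{kA}$ is conjugate to $X_A \times X_k$.
Every mixing shift of finite type with a fixed point is conjugate to $X_A$ for some primitive $A$ with positive trace.

\begin{cor}
\label{Stable}
Let $A$ and $B$ be primitive matrices over $\Z_+$ with positive trace, and let $m \geq 2$ be an integer.
The following are equivalent:
\begin{enumerate}
\item $A$ and $B$ are shift equivalent over $\Z[1/m]$;
\item $X_A \times X_{m^j}$ and $X_B \times X_{m^j}$ are conjugate for all sufficiently large $j$;
\item $X_A \times X_{m^j}$ and $X_B \times X_{m^j}$ are conjugate for some $j \geq 0$.
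\end{enumerate}
In particular, \textup{(ii)} holds for every $m$ if $A$ and $B$ are shift equivalent over $\Z$.
\end{cor}

\begin{proof}
Assume (i).
The ring $\Z[1/m]$ is a principal ideal domain, so $A$ and $B$ are strong shift equivalent over it \cite{BH}.
By Theorem \ref{Main}, they are joined by a chain of elementary equivalences $(R_i,S_i)$ over $\Z[1/m]_+$.
Choose $h \geq 0$ such that all the matrices $m^hR_i$ and $m^hS_i$ are integral.
For $j \geq 2h$, the pairs $(m^{j-h}R_i,\,m^hS_i)$ form a chain over $\Z_+$ from $m^jA$ to $m^jB$.
Williams' theorem \cite{Williams} gives (ii).

Clearly (ii) implies (iii).
If (iii) holds, then Williams' theorem gives a chain $(R_i,S_i)$ over $\Z_+$ from $m^jA$ to $m^jB$.
The pairs $(m^{-j}R_i,S_i)$ join $A$ to $B$ over $\Z[1/m]$, and (i) follows.
\end{proof}

\section{The hypothesis on the trace}

\begin{thm}
\label{TraceZero}
Let $\F$ be a subfield of $\R$ of transcendence degree at least $2$ over $\Q$.
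There are primitive $3 \times 3$ matrices over $\F$ of trace zero which are similar over $\F$, and shift equivalent over $\F_+$, but not strong shift equivalent over $\R_+$.
\end{thm}

The obstruction is the Kirillov--Kostant--Souriau symplectic form, evaluated on two derivations.
It is in the spirit of the $K_2$ obstruction of Wagoner \cite{Wagoner}, which also depends on the vanishing of traces.

Let $D_1,D_2$ be derivations of the field $\R$, applied to matrices entry by entry; they vanish on algebraic numbers.
Let $M$ be a real square matrix whose eigenvalues are algebraic over $\Q$.
Its rational canonical form $M_0$ has algebraic entries.
Writing $M = G^{-1}M_0G$, we see that the equations
\[ D_iM = [M,\xi_i] := M\xi_i - \xi_iM \qquad (i = 1,2) \]
have solutions, for instance $\xi_i = G^{-1}D_iG$.
For any solutions, put
\begin{equation}
\label{Omega}
\omega(M) := \tr(M[\xi_1,\xi_2]) = \tr((D_1M)\,\xi_2) = -\tr(\xi_1\,D_2M).
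\end{equation}
The last two expressions show that $\omega(M)$ does not depend on the choice of $\xi_1$ or of $\xi_2$.

\begin{lemma}
\label{Invariant}
If $R,S$ are nonnegative real matrices such that $RS$ has algebraic eigenvalues and trace zero, then $\omega(RS) = \omega(SR)$.
\end{lemma}

\begin{proof}
The matrix $C := \blk{0}{R}{S}{0}$ has algebraic eigenvalues, so $D_iC = [C,\Xi_i]$ for some $\Xi_i$.
If $\xi_i$ and $\eta_i$ are the diagonal blocks of $\Xi_i$, then the off-diagonal blocks of this equation read
\[ D_iR = R\eta_i - \xi_iR, \qquad D_iS = S\xi_i - \eta_iS. \]
Hence $D_i(RS) = [RS,\xi_i]$ and $D_i(SR) = [SR,\eta_i]$.
Moreover,
\[ \tr(D_1R\,D_2S) = \tr(R\eta_1S\xi_2 + R\eta_2S\xi_1) - \tr(RS\xi_2\xi_1) - \tr(SR\eta_1\eta_2). \]
The first term on the right is symmetric in the indices $1$ and $2$, so
\[ \tr(D_1R\,D_2S) - \tr(D_2R\,D_1S) = \omega(RS) - \omega(SR). \]
Since $R,S \geq 0$ and $\tr(RS) = 0$, one of $R_{jk}$ and $S_{kj}$ vanishes for each pair $(j,k)$.
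Both traces on the left are therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TraceZero}]
Choose algebraically independent $a,x \in \F$, with $a$ small and positive and $x$ close to $1$.
Then
\[ y := \frac{2-x-a}{1-a^2x} \quad \text{and} \quad b := 1 - axy \]
are positive, and they satisfy $x+y+ab = 2$ and $b + axy = 1$.
Put
\[ A := \begin{pmatrix} 0&1&0 \\ 1&0&1 \\ 1&1&0 \end{pmatrix}, \qquad B := \begin{pmatrix} 0&1&a \\ x&0&1 \\ b&y&0 \end{pmatrix}. \]
Both matrices are primitive, and both have characteristic polynomial $z^3 - 2z - 1$.
Its roots are distinct, so $B = W^{-1}AW$ for some $W \in \GL_3(\F)$.
With the right choice of sign for $W$, Perron's theorem shows that $A^kW$ and $W^{-1}A^k$ are positive for large $k$.
They give a shift equivalence over $\F_+$.

Extend the derivations $D_1 := (1-a^2x)\,\partial/\partial x$ and $D_2 := \partial/\partial a$ from $\Q(a,x)$ to $\R$, as is possible in characteristic zero.
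Direct computation gives
\[ D_1B = \begin{pmatrix} 0&0&0 \\ 1-a^2x&0&0 \\ a(x-y)&a^2y-1&0 \end{pmatrix} = [B,\xi_1], \quad \text{where } \xi_1 := \begin{pmatrix} 0&0&0 \\ -a&a^2&0 \\ 1&-a&0 \end{pmatrix}. \]
The first two rows of $D_2B$ are $(0,0,1)$ and $(0,0,0)$, so \eqref{Omega} gives $\omega(B) = -1$.
On the other hand, $\omega(A) = 0$ because $A$ is rational.

Every matrix which is strong shift equivalent to $A$ has trace zero and algebraic eigenvalues.
By Lemma \ref{Invariant}, $\omega$ is constant along any chain of elementary equivalences over $\R_+$ starting at $A$.
No such chain can reach $B$.
\end{proof}

\end{document}
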